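\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{stmt}{}{}{\slshape}{}{\bfseries}{.}{.5em}
  {{\mdseries(#2)} #1}
\newtheoremstyle{para}{}{}{\upshape}{}{\bfseries}{.}{.5em}
  {{\mdseries(#2)} #3}
\theoremstyle{stmt}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\theoremstyle{para}
\newtheorem{pg}[thm]{}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\Ext}{\operatorname{Ext}}

\begin{document}

\title[Rings with unsolvable isomorphism problem]{Constructing
commutative rings with unsolvable isomorphism problem}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
  We show that no algorithm decides whether two finitely generated
  commutative rings are isomorphic. Over every field, the same is true
  of smooth affine varieties, and even of complements of hypersurfaces
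  in an affine space of fixed dimension.
\end{abstract}

\maketitle

\section{introduction}

A finitely generated commutative ring is specified by a finite list of
polynomials, and much of its structure can be computed from that list.
It is natural to ask whether one can also tell when two lists define
isomorphic rings. This can be done if the additive groups are finitely
generated \cite{GS}. The corresponding geometric problem is decidable
for several classes of projective schemes over $\overline{\QQ}$, among
them curves and smooth varieties of general type \cite{Yas}. On the
negative side, no algorithm decides whether some automorphism of a
variety moves a given point into a given subvariety \cite{Poo11}, or
whether one variety embeds in another \cite{KC}. The isomorphism problem
itself is recorded as open in Poonen's survey \cite{Poo14}, for
varieties over $\overline{\QQ}$, for finitely generated commutative
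algebras, and for finitely generated commutative rings. We know of no
later solution.

The approach taken here resembles the construction of big
indecomposable modules by A. Crabbe and J. Striuli \cite{CS}, which
builds on work of W. Hassler and R. Wiegand \cite{HW}. They attach a
module $T$ of finite length to copies of a fixed module $M$, along part
of a minimal generating set of $\Ext^1(M,T)$. Nothing changes away from
the support of $T$, but only the endomorphisms that respect the attached
data survive. A question about the new module thus becomes a question
about the action of the endomorphisms of the old one. We argue similarly
with a fixed ring whose automorphisms act with an unsolvable orbit
problem, and we obtain the following.

\begin{thm}\label{mainIntro}
  There exist an integer $d$, a computable sequence $h_0,h_1,h_2,\dots$
  in $\ZZ[X]=\ZZ[X_1,\dots,X_d]$, and a non-recursive set $\Sigma$ of
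  natural numbers with the following property. For every nonzero
  commutative ring $\kk$ and every $i$, these conditions are equivalent:
  \begin{enumerate}
  \item[(i)] $i\in\Sigma$;
  \item[(ii)] some $\kk$-algebra automorphism of $\kk[X]$ sends $h_0$ to
    $h_i$;
  \item[(iii)] the $\kk$-algebras $\kk[X][1/h_0]$ and $\kk[X][1/h_i]$ are
    isomorphic.
  \end{enumerate}
\end{thm}

For $\kk=\ZZ$, the theorem says that isomorphism of finitely generated
commutative rings is undecidable. For a field $\kk$, such as
$\overline{\QQ}$ or a finite field, it says the same of smooth rational
affine varieties. In both cases one of the two objects can be fixed in
advance. Equivalence of polynomials under polynomial automorphisms is
undecidable as well; in two variables over $\overline{\QQ}$ it is
decidable \cite{MSY}. In characteristic zero we also show that
isomorphism is undecidable among extensions of one fixed regular domain
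by ideals of finite length (Theorem \ref{main2}). The integer $d$ we
obtain is large, and we make no claim about projective varieties or
birational equivalence.

Several other ingredients have known sources. The group in \ref{group}
is a variant of Mihailova's fibre product \cite{Mih}. The descent in
Theorem \ref{main1} is that of Markov and Hurwitz, which was applied to
polynomial automorphisms in \cite{Hor} and \cite{HTZ}. The rings in
\ref{ext} are affine modifications in the sense of \cite{KZ}, and
blow-ups were used to cut an automorphism group down to a stabilizer in
\cite{Poo11} and \cite{Les}. What ties these together is a family of
Markov--Hurwitz polynomials whose symmetries become linear on two fibres
and act there as Mihailova's group.

\section{Preliminaries}

Rings are commutative. The direct sum of $m$ copies of a module $T$ is
written $T^{(m)}$, and ring homomorphisms are applied to vectors entry by
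entry.

\begin{pg}[A fibre product of groups]\label{group}
  Fix a group
  \[
  H=\langle \tau_1,\dots,\tau_{m-1}\mid \tau_1^2,\dots,\tau_{m-1}^2,
  \rho_1,\dots,\rho_l\rangle ,\qquad m\geq3,\quad l\geq 1,
  \]
  with unsolvable word problem; see \ref{involutions}. A \emph{word}
  will mean a word in $\tau_1,\dots,\tau_{m-1}$. Set
  $W=\langle\tau_1,\dots,\tau_m\mid\tau_1^2,\dots,\tau_m^2\rangle$ and
  let $N$ be the normal closure of $\rho_1,\dots,\rho_l$ in $W$. Then
  $W/N$ is the free product $H*\langle\tau_m\rangle$. Put $\rho_0=1$, and
  let $P$ be the subgroup of $W\times W$ generated by the pairs
  \[
  (\tau_i,\ \rho_j\tau_i\rho_j^{-1}),\qquad 1\leq i\leq m,\quad
  0\leq j\leq l.
  \]
  For a word $w$, set $\widehat w=w\tau_mw^{-1}\tau_m\in W$.
\end{pg}

\begin{pg}[Reflections]\label{refl}
  On the free module $\ZZ[t]^{(m)}$, with basis $e_1,\dots,e_m$, consider
  \[
  q(u)=\sum_i u_i^2-t\sum_{i<j}u_iu_j,\qquad
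  b(u,u')=q(u+u')-q(u)-q(u').
  \]
  The rule $\tau_iu=u-b(u,e_i)e_i$ defines an action of $W$ that
  preserves $q$. Explicitly, $\tau_i$ replaces $u_i$ by
  $t\sum_{j\neq i}u_j-u_i$ and leaves the other entries alone. For
  $g\in W$ one has $g\tau_ig^{-1}u=u-b(u,ge_i)ge_i$. We write $e=e_m$.
\end{pg}

The orbits of $P$ on pairs of vectors detect the word problem of $H$.

\begin{lem}\label{orbit}
  Let $w$ be a word.
  \begin{enumerate}
  \item[(a)] If $w=1$ in $H$, then $(1,\widehat w)\in P$.
  \item[(b)] Let $F$ be a field with an absolute value, and let $W$ act
    on $F^{(m)}$ through a homomorphism $\ZZ[t]\to F$ for which
    $|t|\geq7$. If some $(g_0,g_1)\in P$ satisfies $g_0e\in Fe$ and
    $g_1e\in F\widehat we$, then $w=1$ in $H$.
  \end{enumerate}
\end{lem}

\begin{proof}
  (a) The group $P$ contains the diagonal, so
  $N'=\{g\in W\mid(1,g)\in P\}$ is normal in $W$. It contains all the
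  commutators $\rho_j\tau_i\rho_j^{-1}\tau_i$. Hence each $\rho_j$, and
  so each element of $N$, is central modulo $N'$. If $w=1$ in $H$, then
  $w\in N$, and therefore $\widehat w\in N'$.

  (b) We first show that the stabilizer in $W$ of the line $Fe$ is
  $\langle\tau_m\rangle$. Say that an index $j$ \emph{dominates} a
  nonzero vector $u$ if $|u_j|\geq2\sum_{r\neq j}|u_r|$. In that case,
  for $i\neq j$,
  \[
  \Bigl|t\sum_{r\neq i}u_r-u_i\Bigr|\ \geq\ \tfrac72|u_j|-\tfrac12|u_j|
  \ =\ 3|u_j|\ \geq\ 2\sum_{r\neq i}|u_r|,
  \]
  so $i$ dominates $\tau_iu$. The stabilizer contains $\tau_m$, since
  $\tau_me=-e$. If it were larger than $\langle\tau_m\rangle$, it would
  contain some $g\neq1$ whose reduced expression neither begins nor ends
  with $\tau_m$. As $m$ dominates $e$, induction on the length of $g$
  shows that the index of its leftmost letter dominates $ge$. That index
  is not $m$, so $ge\notin Fe$, a contradiction.

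  It follows that $g_0$ and $\widehat w^{-1}g_1$ lie in
  $\langle\tau_m\rangle$. The two components of any element of $P$ agree
  modulo $N$, because this is true of the generators. So the image of
  $\widehat w$ in $H*\langle\tau_m\rangle$ lies in
  $\langle\tau_m\rangle$. If $w\neq1$ in $H$, this image has length four
  in the normal form of the free product, which is impossible.
\end{proof}

We now lift the action of $P$ to a polynomial ring.

\begin{pg}[Vieta involutions]\label{vieta}
  Set $n=m(l+1)$, so that $n\geq6$. List the pairs $(e_i,\rho_je_i)$,
  for $1\leq i\leq m$ and $0\leq j\leq l$, as $(p_{0\nu},p_{1\nu})$ with
  $1\leq\nu\leq n$. Start with $j=0$, so that
  $p_{0\nu}=p_{1\nu}=e_\nu$ for $\nu\leq m$. Over the polynomial ring
  $C=\ZZ[s,t,v,x_1,\dots,x_n]$ form the vectors
  \[
  \xi_0=\sum_\nu x_\nu p_{0\nu},\qquad \xi_1=\sum_\nu x_\nu p_{1\nu}.
  \]
  Put $c=s(s-1)$ and
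  $(\omega_1,\dots,\omega_n)=(t,t^2,\dots,t^{n-1},s+t)$, and define
  \begin{gather*}
  f=(1-s)\,q(\xi_0)+s\,q(\xi_1)
  +c\,\Bigl(x_1\cdots x_n+\sum_\nu\omega_\nu x_\nu\Bigr),\\
  z=v^2+fv-f^3,\qquad h=t(s+t)z.
  \end{gather*}
  Since $q(p_{0\nu})=q(p_{1\nu})=1$, we can write
  $f=x_\nu^2+\alpha_\nu x_\nu+\beta_\nu$, where $\alpha_\nu$ and
  $\beta_\nu$ do not involve $x_\nu$. Note that $\beta_\nu$ has degree at
  most two in $x_1,\dots,x_n$. Let $\sigma_\nu$ be the involution of $C$
  that fixes the variables other than $x_\nu$ and satisfies
  \[
  \sigma_\nu(x_\nu)=-x_\nu-\alpha_\nu=x_\nu-\partial f/\partial x_\nu .
  \]
  Then $\sigma_\nu(f)=f$ and
  \begin{equation}\label{product}
    x_\nu\,\sigma_\nu(x_\nu)=\beta_\nu-f.
  \end{equation}
  Let $\Gamma$ be the group generated by $\sigma_1,\dots,\sigma_n$. Let
  $\iota$ be the involution that sends $v$ to $-v-f$ and fixes the other
  variables. It commutes with $\Gamma$, and both $\Gamma$ and $\iota$ fix
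  $s$, $t$, $f$, $z$ and $h$.

  We say that $\gamma\in\Gamma$ \emph{lies over} $g=(g_0,g_1)\in P$ if
  \begin{equation}\label{over}
    \gamma(\xi_j)\equiv g_j^{-1}\xi_j \pmod{s-j}\qquad\text{for } j=0,1.
  \end{equation}
  Modulo $s-j$ one has $f\equiv q(\xi_j)$, so
  $\partial f/\partial x_\nu\equiv b(\xi_j,p_{j\nu})$ and
  \[
  \sigma_\nu(\xi_j)\equiv\xi_j-b(\xi_j,p_{j\nu})p_{j\nu}.
  \]
  By \ref{refl}, the involutions $\sigma_\nu$ therefore lie over the $n$
  generators of $P$. If $\gamma$ lies over $g$ and $\gamma'$ lies over
  $g'$, then $\gamma\gamma'$ lies over $gg'$. Thus every element of
  $\Gamma$ lies over an element of $P$, and every element of $P$ has an
  element of $\Gamma$ lying over it.
\end{pg}

\begin{pg}[The generic fibre]\label{generic}
  Let $\kk$ be a field; a subscript $\kk$ denotes the tensor product with
  $\kk$ over $\ZZ$. The elements $s,t,z$ of $C_\kk$ are algebraically
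  independent. Set
  \[
  S=\kk[s,t,z][1/h],\qquad K=\kk(s,t,z).
  \]
  Then $S$ is a Laurent polynomial ring in $t$, $s+t$ and $z$. Inverting
  the nonzero elements of $\kk[s,t,z]$ in $C_\kk$ gives the domain
  \[
  D=K[x_1,\dots,x_n,v]/(v^2+fv-f^3-z)=K[x]\oplus K[x]v,
  \]
  on which $\Gamma$ and $\iota$ act. For $u_0,u_1\in K[x]$, set
  \[
  \deg(u_0+u_1v)=\max\{\deg u_0,\ \deg u_1+3n/2\},
  \]
  where the degrees on the right are total degrees in $x_1,\dots,x_n$.
  By Proposition \ref{degree}, this function is additive on products.
  The elements of degree less than one lie in $K$, and those of degree
  one are polynomials of degree one in $x_1,\dots,x_n$.
\end{pg}

The ring $D$ will play the part of the fixed module in \cite{CS}, so we
need to know its automorphisms.

\begin{thm}\label{main1}
  Let $\kk$ be a field and let $\phi$ be a $\kk$-algebra automorphism of
  $D$ with $\phi(S)=S$. Then $\phi=\gamma$ or $\phi=\gamma\iota$ for
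  some $\gamma\in\Gamma$.
\end{thm}

\begin{proof}
  Let $\theta$ be the automorphism of $K$ induced by $\phi$, and let $Q$
  be the field of fractions of $D$. The equation $V^2+UV=U^3+z$ has
  discriminant $-z(1+432z)\neq0$, so it defines an elliptic curve $E$
  over $K$. Its $j$-invariant is $-1/(z(1+432z))$; see
  \cite[III.1]{Sil}. The subring $B=K[f,v]$ of $D$ is the coordinate ring
  of $E$ with its origin removed. Let $E^\theta$ be the elliptic curve
  obtained on replacing $z$ by $\theta(z)$. Then $(\phi(f),\phi(v))$ is a
  point of $E^\theta$ with coordinates in $Q$.

  \emph{Step 1: $\phi(B)=B$.} The field $Q$ has transcendence degree $n$
  over $K$ and is algebraic over $K(f,x_1,\dots,x_{n-1})$. So
  $f,x_1,\dots,x_{n-1}$ are algebraically independent over $K$. Fix
  $i<n$, and set
  \[
  K_i'=K(x_r\mid r\neq i,n),\qquad K_i=K_i'(f,v).
  \]
  As a polynomial in $x_i,x_n$ over $K_i'$, the element $f$ has degree
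  two, with leading form $x_i^2+\kappa x_ix_n+x_n^2$. Here
  $\kappa-c\prod_{r\neq i,n}x_r\in K$, so $\kappa^2\neq4$. Hence we can
  translate $x_i,x_n$ by elements of $K'_i$ to remove the linear terms.
  This gives generators $Y,Z$ of $Q$ over $K_i$ with
  \[
  Y^2+\kappa YZ+Z^2=f-\kappa'\qquad\text{for some }\kappa'\in K_i'.
  \]
  Since $\kappa^2\neq4$ and $f\neq\kappa'$, this equation defines a
  smooth projective conic over $K_i$, in every characteristic. Its
  function field is $Q$, because $x_i$ is transcendental over $K_i$. By
  L\"uroth's theorem, a rational map from a smooth conic to an elliptic
  curve is constant. As $K_i$ is algebraically closed in $Q$, both
  $\phi(f)$ and $\phi(v)$ lie in $K_i$.

  The elements $x_1,\dots,x_{n-1}$ are algebraically independent over
  $K(f,v)$, so
  \[
  \textstyle\bigcap_{i<n}K_i=K(f,v)=K(f)\oplus K(f)v.
  \]
  Moreover $K[x]\cap K(f)=K[f]$: if a reduced fraction in $f$ lies in
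  $K[x]$, then by B\'ezout's identity its denominator is a unit of
  $K[x]$. Therefore $D\cap K(f,v)=B$, and $\phi(B)\subseteq B$. The same
  argument applies to $\phi^{-1}$.

  \emph{Step 2: $\phi$ fixes $z$ and $f$.} By Step 1, the point
  $(\phi(f),\phi(v))$ defines an isomorphism over $K$ between the affine
  parts of $E$ and $E^\theta$. It extends to an isomorphism of elliptic
  curves. Comparing $j$-invariants gives
  \[
  (\theta(z)-z)\bigl(1+432(\theta(z)+z)\bigr)=0.
  \]
  If the second factor were zero, then $432\neq0$ in $\kk$ and
  $\theta(z)=-z-1/432$. This is not a unit of $S$, whereas $z$ is. So
  $\theta(z)=z$ and $E^\theta=E$. The $j$-invariant of $E$ is neither $0$
  nor $1728$, so the only automorphisms of $E$ are $\pm1$
  \cite[Theorem III.10.1]{Sil}. Thus $\phi(f)=f$, and $\phi(v)$ is $v$ or
  $-v-f$.

  \emph{Step 3: descent.} Set $d_\nu=\deg\phi(x_\nu)$ and
  $\delta=\sum_\nu d_\nu$. These numbers lie in $\frac12\ZZ$, and
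  $d_\nu\geq1$ because $\phi(x_\nu)\notin K$. Replacing $\phi$ by a
  suitable $\phi\gamma$ with $\gamma\in\Gamma$, we may assume that
  $\delta$ is as small as possible. Let $f^\theta$ be the polynomial
  obtained by applying $\theta$ to the coefficients of $f\in K[x]$. By
  Step 2,
  \begin{equation}\label{fixed}
    f^\theta(\phi(x_1),\dots,\phi(x_n))=f.
  \end{equation}
  Suppose that $\delta>n$, and choose $\nu$ with $d_\nu$ maximal. On the
  left of (\ref{fixed}), the term $\theta(c)\phi(x_1)\cdots\phi(x_n)$ has
  degree $\delta$, and all other terms have degree at most $2d_\nu$. The
  right side has degree $n$. Hence $n<\delta\leq2d_\nu$, and in
  particular $d_\mu<d_\nu$ for all $\mu\neq\nu$. Applying $\phi$ to
  (\ref{product}), we get
  \[
  d_\nu+\deg\phi\sigma_\nu(x_\nu)=\deg(\phi(\beta_\nu)-f)
  \leq\max\Bigl\{2\max_{\mu\neq\nu}d_\mu,\ n\Bigr\}<2d_\nu.
  \]
  So $\phi\sigma_\nu$ has a smaller value of $\delta$, a contradiction.
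  Therefore $d_\nu=1$ for all $\nu$.

  \emph{Step 4: the linear case.} We compare homogeneous components in
  (\ref{fixed}). Degree $n$ and unique factorization give
  $\phi(x_\nu)=\lambda_\nu x_{\pi(\nu)}+\lambda'_\nu$, where $\pi$ is a
  permutation, $\lambda_\nu,\lambda_\nu'\in K$, and
  $\theta(c)\prod_\nu\lambda_\nu=c$. Since $n-1>2$, degree $n-1$ gives
  $\lambda'_\nu=0$ for all $\nu$. The coefficients of the squares give
  $\lambda_\nu=\pm1$, and so $\theta(c)=\pm c$. Degree one gives
  \begin{equation}\label{linear}
    \lambda_\nu\,\theta(c)\,\theta(\omega_\nu)=c\,\omega_{\pi(\nu)}.
  \end{equation}
  Thus $\theta$ permutes $t,t^2,\dots,t^{n-1},s+t$ up to sign. The only
  member of this list whose $(n-1)$st power is again a member, up to
  sign, is $t$. So $\theta(t)=\pm t$, the permutation $\pi$ is trivial,
  and $\theta(s+t)=\pm(s+t)$. In particular $\theta(s)$ is a linear form
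  in $s$ and $t$. The equality $\theta(s)^2-\theta(s)=\pm(s^2-s)$ now
  forces $\theta(s)=s$, and then $\theta(s+t)=\pm(s+t)$ forces
  $\theta(t)=t$. Hence $\theta$ is the identity, and (\ref{linear})
  yields $\lambda_\nu=1$. By Step 2, $\phi$ is the identity or $\iota$.
\end{proof}

It remains to attach data which an automorphism must respect. As in
\cite{CS}, we use an extension whose components are independent
generators of an Ext module. The torsion module is placed on the right,
so that the middle term is free.

\begin{pg}[Extensions]\label{ext}
  Set $\Lambda=\ZZ[s,t]$, $T=\Lambda/c\Lambda$, and
  $L=\Lambda\oplus\Lambda x_1\oplus\dots\oplus\Lambda x_n\subseteq C$.
  Then $\Ext^1_\Lambda(T,L)=L/cL$. For a pair $a=(a_0,a_1)$ of vectors in
  $\ZZ[t]^{(m)}$, define $\ell_1,\dots,\ell_m\in L$ by
  \[
  (\ell_1,\dots,\ell_m)=(1-s)(\xi_0-a_0)+s(\xi_1-a_1).
  \]
  Each $\ell_i$ is the sum of $x_i$ and a $\Lambda$-linear combination of
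  $1,x_{m+1},\dots,x_n$. So the classes of $\ell_1,\dots,\ell_m$ are part
  of a basis of $\Ext^1_\Lambda(T,L)$ over $T$. The element of
  $\Ext^1_\Lambda(T^{(m)},L)$ with these components is represented by
  \[
  0\to L\to L_a\to T^{(m)}\to0,\qquad
  L_a=L+\sum_{i=1}^m\Lambda y_i,\qquad y_i=\ell_i/c.
  \]
  Let $C_a$ be the subring of $C[1/c]$ generated by $C$ and $L_a$. By the
  shape of the $\ell_i$,
  \begin{equation}\label{coordinates}
    C_a=\ZZ[s,t,v,y_1,\dots,y_m,x_{m+1},\dots,x_n]
  \end{equation}
  is a polynomial ring in $n+3$ variables, and $C_a[1/c]=C[1/c]$. Given a
  field $\kk$, set
  \[
  A=C_\kk[1/h],\qquad A_a=(C_a)_\kk[1/h].
  \]
  Then $S\subseteq A\subseteq A_a\subseteq D$, and $D$ is the
  localization of both $A$ and $A_a$ at $S\setminus\{0\}$.
\end{pg}

\begin{lem}\label{classes}
  Let $\kk$ be a field and let $a$, $a'$ be pairs as in \ref{ext}.
  \begin{enumerate}
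  \item[(a)] If $\gamma\in\Gamma$ lies over $g\in P$, then
    $\gamma(C_a)=C_{ga}$. Also $\iota(C_a)=C_a$.
  \item[(b)] If $A_a=A_{a'}$ inside $D$, then $a_j$ and $a'_j$ have the
    same image in $\kk[t]^{(m)}$, for $j=0,1$.
  \item[(c)] In each of $A$ and $A_a$, the $\kk$-subalgebra generated by
    the units is $S$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Set $\eta_j=(\xi_j-a_j)/(s-j)$ and $y=(y_1,\dots,y_m)$. The equalities
  \[
  y=\eta_1-\eta_0,\qquad \eta_0=(s-1)y+(\xi_0-a_0)-(\xi_1-a_1)
  \]
  show that $C_a$ is generated over $C$ by the entries of $\eta_0$ and
  $\eta_1$.

  (a) By (\ref{over}), the vector $\gamma(\eta_j)$ differs from
  $g_j^{-1}(\xi_j-g_ja_j)/(s-j)$ by a vector with entries in $C$. Since
  $g_j$ acts by an invertible matrix over $\ZZ[t]$, this gives
  $\gamma(C_a)=C_{ga}$. The involution $\iota$ preserves $C$ and fixes
  $\eta_0$ and $\eta_1$.

  (b) The entries of $(a_j-a'_j)/(s-j)$ lie in $A_a$. The prime element
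  $s-j$ of the polynomial ring $(C_a)_\kk$ does not divide $h$, because
  $z$ is monic in $v$. So it divides the entries of $a_j-a_j'$ in
  $(C_a)_\kk$. These entries lie in $\kk[t]$, and hence they are zero.

  (c) It suffices to show that $t$, $s+t$ and $z$ are irreducible in the
  polynomial rings $C_\kk$ and $(C_a)_\kk$. This is clear for $t$ and
  $s+t$. As $z$ is a monic quadratic in $v$, a factorization of $z$ would
  give $u\in\kk(s,t)[x]$ with $u^2+fu=f^3$. Then $\deg u>n$, and the
  leading form of $u$ would be a square root of $c^3(x_1\cdots x_n)^3$.
  No such square root exists.
\end{proof}

\section{Main Results}

For a word $w$, set $a(w)=(e,\widehat we)$. The empty word, written $1$,
gives $a(1)=(e,e)$. We begin with the statement closest to \cite{CS}, in
which the attached module has finite length and is recovered as the
largest ideal of finite length.

\begin{thm}\label{main2}
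  Let $\kk$ be a field of characteristic zero and let $A$ be the regular
  domain of \ref{ext}. From a word $w$ one can compute a finite
  presentation, with integer coefficients, of a $\kk$-algebra $R_w$ with
  the following properties. There is an exact sequence
  \[
  0\to T_w\to R_w\to A\to0,
  \]
  in which $T_w$ is an ideal of finite length, and $R_w\cong R_1$ as
  $\kk$-algebras if and only if $w=1$ in $H$.
\end{thm}

\begin{proof}
  For $j=0,1$ and a pair $a$, consider the following ideals of $A$:
  \begin{align*}
    \mathfrak m_j&=(s-j,\ t-7,\ v-1,\ x_1,\dots,x_n),\\
    J_j(a)&=(s-j,\ t-7,\ v-1,\ b(a_j,\xi_j))+(x_1,\dots,x_n)^2.
  \end{align*}
  At the point defined by the generators of $\mathfrak m_j$ one has $f=0$
  and $h=7(7+j)\neq0$. So $\mathfrak m_j$ is a maximal ideal, and
  $J_j(a)$ is $\mathfrak m_j$-primary. Set $I_w=J_0(a(w))J_1(a(w))$ and
  \[
  R_w=A[\varepsilon]/(\varepsilon^2,\ \varepsilon I_w),\qquad
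  T_w=\varepsilon R_w\cong A/I_w.
  \]
  Modulo $s-j$, each $\sigma_\nu$ is a linear substitution in
  $x_1,\dots,x_n$. So if $\gamma$ lies over $g$, then
  $\gamma(\mathfrak m_j)=\mathfrak m_j$, and (\ref{over}) gives
  $\gamma(J_j(a))=J_j(ga)$. If $w=1$ in $H$, then by Lemma
  \ref{orbit}(a) some $\gamma$ lies over $(1,\widehat w)$. It carries
  $I_1$ to $I_w$, and hence $R_1\cong R_w$.

  Conversely, an isomorphism $R_1\to R_w$ carries $T_1$ onto $T_w$, as
  these are the largest ideals of finite length. It induces an
  automorphism $\phi$ of $A$, and comparing annihilators gives
  $\phi(I_1)=I_w$. By Lemma \ref{classes}(c), $\phi$ preserves $S$ and
  extends to $D$. By Theorem \ref{main1}, it is $\gamma$ or $\gamma\iota$
  for some $\gamma\in\Gamma$. The second case is excluded, because $\phi$
  must permute $\mathfrak m_0$ and $\mathfrak m_1$, while
  $\gamma\iota(\mathfrak m_j)$ contains $v+1$. Let $\gamma$ lie over
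  $g=(g_0,g_1)$. Then $J_j(ga(1))=J_j(a(w))$ for $j=0,1$.

  Now put $t=7$. The ideal $J_j(a)$ determines the linear form
  $b(a_j,\xi_j)$ up to a nonzero scalar. For $i\leq m$, the coefficient
  of $x_i$ in this form is $b(a_j,e_i)$. The matrix of $b$ has
  eigenvalues $9$ and $9-7m$, so it is invertible, and $J_j(a)$
  determines the line $\QQ a_j$. Thus $g_0e\in\QQ e$ and
  $g_1e\in\QQ\widehat we$. By Lemma \ref{orbit}(b), $w=1$ in $H$.
\end{proof}

With the extensions of \ref{ext} in place of the ideals $T_w$, the same
argument needs neither nilpotents nor a hypothesis on the characteristic.

\begin{proof}[Proof of Theorem \ref{mainIntro}]
  Enumerate the words effectively as $w_0,w_1,\dots$, with $w_0$ empty,
  and set $\Sigma=\{i\mid w_i=1\text{ in }H\}$. This set is not
  recursive. Put $d=n+3$. For each $i$, identify $C_{a(w_i)}$ with
  $\ZZ[X_1,\dots,X_d]$ by means of the coordinates (\ref{coordinates}),
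  and let $h_i$ be the polynomial that corresponds to $h$. To compute it,
  one solves the equations $\ell_r=cy_r$ for $x_1,\dots,x_m$ and
  substitutes the result in $h$. Fix $i$ and write $w=w_i$.

  Assume (i). By Lemma \ref{orbit}(a) and \ref{vieta}, some
  $\gamma\in\Gamma$ lies over $(1,\widehat w)$. By Lemma
  \ref{classes}(a), it maps $C_{a(1)}$ isomorphically onto $C_{a(w)}$,
  and it fixes $h$. In coordinates, this is an automorphism of $\ZZ[X]$
  that sends $h_0$ to $h_i$. Tensoring with $\kk$ gives (ii). It is clear
  that (ii) implies (iii).

  Assume (iii). After reducing modulo a maximal ideal of $\kk$, we may
  suppose that $\kk$ is a field. We then have a $\kk$-algebra isomorphism
  $\phi\colon A_{a(1)}\to A_{a(w)}$. By Lemma \ref{classes}(c),
  $\phi(S)=S$, so $\phi$ extends to an automorphism of $D$. By Theorem
  \ref{main1}, it is $\gamma$ or $\gamma\iota$ for some
  $\gamma\in\Gamma$. Let $\gamma$ lie over $g=(g_0,g_1)\in P$. In either
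  case, Lemma \ref{classes}(a) gives
  \[
  A_{ga(1)}=\phi(A_{a(1)})=A_{a(w)}.
  \]
  By Lemma \ref{classes}(b), the equalities $g_0e=e$ and
  $g_1e=\widehat we$ hold in $\kk[t]^{(m)}$. Apply Lemma \ref{orbit}(b)
  to the field $\kk(t)$, with the absolute value that takes the value
  $7^r$ on polynomials of degree $r$. It yields $w=1$ in $H$, which is
  (i).
\end{proof}

\section{Appendix}

For completeness we justify two standard facts that were used in
Section 2.

\begin{pg}[Groups generated by involutions]\label{involutions}
  By the Novikov--Boone theorem, there is a finitely presented group
  $G$, with generators $g_1,\dots,g_r$, whose word problem is unsolvable
  \cite[Chapter 12]{Rot}. Set $G_0=G$. For $1\leq i\leq r$, let $G_i$ be
  obtained from $G_{i-1}$ by adding a generator $\epsilon_i$ and the
  relations $\epsilon_i^2=(\epsilon_ig_i)^2=1$. Then
  \[
  G_i=G_{i-1}*_{\langle g_i\rangle}
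  \bigl(\langle g_i\rangle\rtimes\ZZ/2\bigr),
  \]
  where $\ZZ/2$ acts by inversion. The factors of an amalgamated product
  embed in it \cite[Chapter 11]{Rot}. So $G$ embeds in $H=G_r$, and the
  word problem of $H$ is unsolvable. In terms of the $2r$ generators
  $\epsilon_i$ and $\epsilon_ig_i$, the group $H$ has a presentation of
  the form required in \ref{group}.
\end{pg}

\begin{prp}\label{degree}
  For nonzero $u,u'\in D$, the function defined in \ref{generic}
  satisfies $\deg(uu')=\deg u+\deg u'$.
\end{prp}

\begin{proof}
  Give each $x_\nu$ weight one and $v$ weight $3n/2$, and consider the
  graded ring
  \[
  \overline D=K[x,v]/\bigl(v^2-c^3(x_1\cdots x_n)^3\bigr)
  =K[x]\oplus K[x]v.
  \]
  It is a domain, because $c^3(x_1\cdots x_n)^3$ is not a square in
  $K(x_1,\dots,x_n)$. For a nonzero $u\in D$, let
  $\overline u\in\overline D$ be its component of highest weight; that
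  weight is $\deg u$. In $D$ one has $v^2=f^3-fv+z$, which is
  $c^3(x_1\cdots x_n)^3$ plus terms of weight less than $3n$. So $uu'$
  has no terms of weight greater than $\deg u+\deg u'$, and its component
  of that weight is $\overline u\,\overline{u'}\neq0$.
\end{proof}

\end{document}
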